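\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{addendum}[theorem]{Addendum}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\PP{\mathbb P}
\def\cO{\mathcal O}
\def\cE{\mathcal E}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\tX{\tilde X}
\def\tD{\tilde D}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rk}

\title{Rational and elliptic curves on smooth surfaces in $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the rational and elliptic curves on an arbitrary smooth complex
surface of degree $d\ge20$ in $\PP^3$ have total degree at most $10d^2+O(d)$.
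The bound is explicit and has the optimal order of growth. For large~$d$, it is
smaller than the classical bound $11d^2+O(d)$ for the lines alone.
For lines of the first kind, we lower the leading coefficient to $65/8$.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$ throughout. A curve is called \emph{rational} or
\emph{elliptic} if it is irreducible and has geometric genus $0$ or~$1$,
respectively; its singularities may be arbitrary.

\subsection{The curve counting problem}\label{s.problem}
For $K3$-surfaces, the question of how many lines a smooth surface can carry has
been answered in full. The maximum is $64$ for quartics
(Segre~\cite{Segre}, Rams and Sch\"utt~\cite{RS}), and the maxima for all higher
polarizations were found by Degtyarev~\cite{Degtyarev}. The latter work depends on
the Torelli theorem and on lattices of rank at most~$22$. Much less is known about
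surfaces of general type.

Let $X\subset\PP^3$ be a smooth surface of degree $d\ge5$. The number of lines
in~$X$ is at most $d(11d-24)$ by Salmon and Clebsch, at most $(d-2)(11d-6)$ by
Segre~\cite{Segre}, and at most $11d^2-30d+18$ by Bauer and Rams~\cite{BR}.
The Fermat surface has $3d^2$ lines, and better examples exist in a few degrees
(see~\cite{BS,CHM,YZ}). The upper bounds all come from the flecnodal divisor,
which detects only lines. For curves of degree at most $d-2$,
Colliot-Th\'el\`ene~\cite[Appendix]{HB} proved that a bound depending only on~$d$
exists.

Rational and elliptic curves of all degrees can be counted at once on the minimal
surfaces of general type with $c_1^2>c_2$. Their finiteness is due to
Bogomolov~\cite{Bogomolov}, and effective bounds were derived from orbifold versions
of the Miyaoka--Yau inequality by Langer~\cite{Langer:orb} and
Miyaoka~\cite{Miyaoka:orbi,Miyaoka:lines}; see also~\cite{LM}.
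No smooth surface of general type in $\PP^3$ is covered by these results, since
$c_1^2-c_2=d(10-4d)<0$. More recently, Xie and Zhao~\cite{XZ} showed that a
\emph{general} surface of degree $d\ge18$ has no rational or elliptic curves.
Finiteness and boundedness of such curves on arbitrary surfaces of general type
are treated in the preprints~\cite{Entire,SMT}. We do not use these preprints, and we
claim no priority for finiteness as such. Our subject is the size of the bound.

\subsection{Common notation}\label{s.notation}
From now on, $X\subset\PP^3$ is a smooth surface of degree $d\ge5$. We write
$\Omega:=\Omega^1_X$ and denote by $h$ and $K=(d-4)h$ the hyperplane and canonical
classes. One has
\begin{equation}\label{eq.Chern}
h^2=d,\qquad c_2(X)=d(d^2-4d+6),\qquad 3c_2(X)-K^2=2d(d-1)^2.
\end{equation}
To a reduced, possibly reducible, curve $D\subset X$ we attach the following numbers:
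\begin{itemize}
\item the degree $n=n(D):=h\cdot D$;
\item the sum $\gamma=\gamma(D):=\sum(2g_i-2)$, where $g_i$ are the geometric genera
of the components of~$D$;
\item the difference $\nu=\nu(D):=K\cdot D-\gamma$;
\item the number $s=s(D)$ of singular points of~$D$.
\end{itemize}
By the Hodge index theorem, $D^2\le n^2/d$.

\subsection{Principal results}\label{s.results}
The main theorem bounds all rational and elliptic curves simultaneously.

\begin{theorem}[see \S\ref{proof.main}]\label{th.main}
Let $X\subset\PP^3$ be a smooth surface of degree $d\ge20$. Then the sum of the degrees
of all rational and elliptic curves in~$X$ does not exceed
\[
M(d):=\frac{2d(d-4)(5d-14)^2}{5d^2-108d+220}=10d^2+120d+O(1).
\]
\end{theorem}

For example, $X$ has at most $5d^2+O(d)$ conics. The lines in the Fermat surface show that
the exponent~$2$ in Theorem~\ref{th.main} is optimal and that the coefficient $10$
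cannot be replaced with anything below~$3$.

The proof also gives an explicit inequality for curves of any genus.

\begin{addendum}[see \S\ref{proof.genus}]\label{ad.genus}
If $d\ge30$, then every reduced curve $D\subset X$ satisfies
\[
n(D)\le\frac{6(2d-5)}{2d^2-64d+125}\Bigl(d(d-4)(2d-5)+2\max\{\gamma(D),0\}\Bigr).
\]
\end{addendum}

For lines, one can do better by taking their valencies into account. The planes
through a line $l\subset X$ cut on~$X$ a pencil of residual curves of degree $d-1$.
Following Segre, we say that $l$ is of the \emph{first kind} if a general point of~$l$ is
not an inflection point of the residual curve through this point.

\begin{theorem}[see \S\ref{proof.lines}]\label{th.lines}
A smooth surface $X\subset\PP^3$ of degree $d\ge20$ contains at most
\[
\max\bigl\{8d^2,\ \tfrac58d(13d-24)+33\bigr\}
\]
lines of the first kind. If no plane section of~$X$ has a point of multiplicity three
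or more, this number bounds the count of all lines in~$X$.
\end{theorem}

These results fall short of a sharp bound. We do not expect the constants $10$ and $65/8$
to be optimal, and the theorems say nothing about $5\le d\le19$. In particular, we do not
prove the bound $d(7d-12)$ on the number of lines, which Boissi\`ere and Sarti~\cite{BS}
obtained under extra hypotheses and which is attained for $d=3,4,6,8,12$.

\subsection{Idea of the proof}\label{s.idea}
Simpson~\cite{Simpson} obtains the Miyaoka--Yau inequality as the Bogomolov inequality
for the Higgs bundle $\cO\oplus\Omega$. In these terms, the orbifold inequality
of~\cite{Miyaoka:orbi} amounts to allowing the conormal direction of a curve~$D$ to have a
pole of fractional order~$\alpha$ along~$D$. We borrow from~\cite{Langer:orb,Miyaoka:orbi}
the fractional weight and its optimization against the Hodge index theorem, but
we work with the symmetric square
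\[
S^2(\cO\oplus\Omega)=\cO\oplus\Omega\oplus S^2\Omega
\]
and allow a pole in only \emph{one} of its six directions, the square of the conormal.
The result is not the symmetric square of an orbibundle. If $D$ has large degree and small
genus, its discriminant is negative even when $c_1^2$ is somewhat smaller than~$c_2$.
(Producing instability by a modification along a curve is the device behind
Bogomolov's restriction theorem, see~\cite[\S7.3]{HL}.)

To reach a contradiction, we show that the bundle is semistable. Polar curves dispose of
all Higgs subsheaves except those defined by a foliation tangent to most of~$D$.
A curve tangent to a foliation has few singular points, and this case is excluded by a second
application of the same inequality, with a different weight.

\subsection{Contents of the paper}
In \S\ref{S.prelim}, we collect the facts on Higgs bundles and elementary modifications that we
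need and bound the degrees of subsheaves of $\Omega$ and $S^2\Omega$.
In \S\ref{S.bundle}, we construct the Higgs bundle of a curve and estimate its discriminant;
the key statement is Proposition~\ref{prop.discr}.
In \S\ref{S.stability}, we study the semistability of this bundle and prove the results of
\S\ref{s.results}.

\section{Preliminaries}\label{S.prelim}

In this section, $Y$ is a smooth projective surface with a generically finite morphism $Y\to X$,
and $G$ is a finite group acting on~$Y$ over~$X$. Sheaves and classes pulled back to~$Y$ keep their
names. Thus, $\Omega$ is the pull-back of $\Omega_X^1$, whereas the cotangent bundle of~$Y$
is~$\Omega_Y$. The class~$h$ is nef on~$Y$, and $h^2>0$. For a torsion free sheaf~$\cW$ on~$Y$, we put
\[
\delta(\cW):=\frac{c_1(\cW)\cdot h}{h^2},
\]
both products being computed on~$Y$. For example, $\delta(\Omega)=d-4$.

\subsection{Higgs bundles}\label{s.Higgs}
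A \emph{Higgs sheaf} is a torsion free sheaf $\cV$ with a homomorphism
$\theta\colon\cV\to\cV\otimes\Omega_Y$ such that $\theta\wedge\theta=0$. A \emph{Higgs subsheaf}
is a subsheaf $\cW$ with $\theta(\cW)\subset\cW\otimes\Omega_Y$.
The \emph{discriminant} of a sheaf of rank~$r$ is
\[
\Delta(\cV):=2rc_2(\cV)-(r-1)c_1^2(\cV)=c_1^2(\cV)-2r\ch_2(\cV).
\]

\begin{theorem}[Simpson~\cite{Simpson}; see also~\cite{Langer:Higgs}]\label{th.Simpson}
If a Higgs sheaf $\cV$ on a smooth complex projective surface is slope semistable with respect to an
ample class, then $\Delta(\cV)\ge0$.
\end{theorem}

(In~\cite{Simpson}, this is proved for stable Higgs bundles. The general case follows by
passing to the double duals of the Jordan--H\"older factors and using the Hodge index theorem.)

We need a version for the nef class~$h$. Call a $G$-equivariant Higgs bundle~$\cV$
\emph{$h$-semistable} if
$\delta(\cW)/\rank\cW\le\delta(\cV)/\rank\cV$
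for each $G$-invariant Higgs subsheaf $\cW\ne0$.

\begin{corollary}\label{cor.BG}
If $\cV$ is $h$-semistable, then $\Delta(\cV)\ge0$.
\end{corollary}

\begin{proof}
Pick a $G$-invariant ample class~$A$ and let $h_\epsilon:=h+\epsilon A$, where $\epsilon>0$ is rational.
The Harder--Narasimhan filtration of the Higgs bundle~$\cV$ with respect to~$h_\epsilon$ is unique,
hence $G$-invariant. Denote its factors by~$\cV_i$, their ranks by~$r_i$, and let
$\xi_i:=c_1(\cV_i)/r_i-c_1(\cV)/r$, where $r:=\rank\cV$.

The $A$-degrees of the subsheaves of~$\cV$ are bounded from above. Together with the
$h$-semistability, this shows that the $h_\epsilon$-slope of each term of the filtration exceeds
that of~$\cV$ by at most $O(\epsilon)$. Applying this to the first and to the last proper term,
we obtain $\xi_i\cdot h_\epsilon=O(\epsilon)$ for all~$i$. By Theorem~\ref{th.Simpson} and the Hodge
index theorem,
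\[
\frac{\Delta(\cV)}r=\sum_i\frac{\Delta(\cV_i)}{r_i}-\sum_ir_i\xi_i^2
\ge-\sum_ir_i\frac{(\xi_i\cdot h_\epsilon)^2}{h_\epsilon^2}.
\]
Since $h^2>0$, the right hand side tends to~$0$ with~$\epsilon$.
\end{proof}

\subsection{Elementary modifications}\label{s.modifications}
Consider a vector bundle $\cE$ on~$Y$, an effective divisor $F=\sum k_iF_i$, regarded as a subscheme,
and a subbundle $\cU\subset\cE|_F$ of rank~$r$. Put $\deg_F\cU:=\sum k_i\deg(\cU|_{F_i})$.
The \emph{modification of $\cE$ along~$\cU$} is the preimage $\cE'\subset\cE(F)$ of $\cU(F)$.
Locally, one chooses a basis of~$\cE$ whose first $r$ elements span~$\cU$ over~$F$ and divides these
elements by the equation of~$F$. Thus, $\cE'$ is locally free and $\cE'/\cE\cong\cU(F)$.
By the Riemann--Roch theorem,
\begin{equation}\label{eq.modification}
c_1(\cE')=c_1(\cE)+rF,\qquad
\ch_2(\cE')=\ch_2(\cE)+\deg_F\cU+\tfrac12rF^2.
\end{equation}

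\subsection{Polar curves}\label{s.polar}
The next lemma can be regarded as a numerical counterpart of Sakai's theorem~\cite{Sakai}
on the absence of symmetric differentials on smooth surfaces in~$\PP^3$.

\begin{lemma}\label{lem.polar}
Let $\cW\subset S^j\Omega$ be a subsheaf of rank~$r$ on~$Y$. Then
\[
\delta(\cW)\le-1,\quad-2,\quad d-6
\qquad\text{for}\qquad
(j,r)=(1,1),\quad(2,1),\quad(2,2),
\]
respectively.
\end{lemma}

\begin{proof}
For $q\in\PP^3$, let $P_q\subset Y$ be the pull-back of the polar curve, which consists of the
points $x\in X$ whose tangent plane contains~$q$. Since $X$ is smooth, these curves form a base
point free linear system in the class $(d-1)h$. Hence, a general~$P_q$ is smooth and avoids the
finitely many points where $\cW$ is not locally free.

If $q\notin X$, the section of $T_{\PP^3}(-1)$ defined by~$q$ has no zeros on~$X$ and is
tangent to~$X$ along the polar curve. This gives us an exact sequence
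\[
0\to\Lambda\to\Omega|_{P_q}\to\cO(-1)\to0,\qquad\Lambda\cong\cO(d-3).
\]
The quotient $Q:=S^j\Omega|_{P_q}/\Lambda^rS^{j-r}\Omega$ is a bundle of rank~$r$. In the three
cases in the statement, its determinant is $\cO(-1)$, $\cO(-2)$, and $\cO(d-6)$.

Fix a general point $y\in Y$. As $q$ varies in the corresponding tangent plane, the line
$\Lambda_y\subset\Omega_y$ takes all possible values. A nonzero binary form has finitely many linear
factors, and a plane in $S^2\Omega_y$ contains at most two squares up to proportionality.
Therefore, $\cW_y\to Q_y$ is an isomorphism for a general~$q$ in this plane.
The pairs $(y,q)$ with $y\in P_q$ form an irreducible fourfold, and the pairs for which this property
fails lie in a subvariety of dimension at most three. It follows that, for a general $q\in\PP^3$, the map
$\cW|_{P_q}\to Q$ is an isomorphism outside a finite set. Hence, $c_1(\cW)\cdot P_q\le\deg Q$,
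which is the required inequality.
\end{proof}

\section{The Higgs bundle of a curve}\label{S.bundle}

In this section, we fix a reduced curve $D\subset X$ and a rational number $0<\alpha<1$.

\subsection{The embedded resolution}\label{s.resolution}
Let $\pi\colon\tX\to X$ be the minimal sequence of blow-ups such that the strict transform~$\tD$ is smooth
and $\tD+R$ has normal crossings, $R$ being the reduced exceptional divisor. For each center~$q$,
denote by $m_q\ge1$ the multiplicity at~$q$ of the strict transform of~$D$ and by $E_q\subset\tX$ the
total transform of the exceptional curve. The classes~$E_q$ are pairwise orthogonal, and $E_q^2=-1$.

A center is called \emph{proper}, \emph{free}, or \emph{satellite} if it lies on none, one, or
two of the exceptional curves present at the moment. The proper centers are the singular points of~$D$.
We denote them by~$p$, and we write $\sum'$ and $\sum''$ for sums over the free and satellite centers,
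respectively. Let
\[
Z:=\sum_pE_p,\qquad B:=\tD+\sum\nolimits'E_q,\qquad\rho:=\sum\nolimits''m_q.
\]
By induction on the number of blow-ups, one has $R=Z-\sum''E_q$, and the Jacobian divisor of~$\pi$ is
$K_{\tX/X}=\sum E_q$, the sum running over all centers. Hence,
\begin{equation}\label{eq.B}
B=K_{\tX/X}+\tD+R-2Z,\qquad\rho=(Z-R)\cdot\tD.
\end{equation}
We use the letters $z$ and~$b$ for local equations of $Z$ and~$B$.

\begin{lemma}\label{lem.N}
Each local section of $\pi^*\Omega$, regarded as a form on~$\tX$, lies in $z\,\Omega_{\tX}(\log R)$.
Furthermore, there is a line subbundle $\cN\subset\pi^*\Omega|_B$ with the following properties:
\begin{enumerate}
\item\label{N.log}
if a local section $\omega$ of $\pi^*\Omega$ restricts on~$B$ to a section of~$\cN$, then
$\omega\in zb\,\Omega_{\tX}(\log(\tD+R))$;
\item\label{N.node}
if $p=\{xy=0\}$ is a node of~$D$, then $\cN$ is generated by~$dy$ along the strict transform of the
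branch $\{y=0\}$;
\item\label{N.degree}
$\deg_B\cN=\nu+\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Local coordinates $x,y$ at a proper center~$p$ generate the ideal $(z)$ along~$E_p$. Hence, $dx/z$ and $dy/z$
have logarithmic poles along~$R$. This proves the first assertion and defines a homomorphism
\[
\varphi\colon\pi^*\Omega(Z)\to\Omega_{\tX}(\log(\tD+R)).
\]
By~\eqref{eq.B}, the divisor of $\det\varphi$ is~$B$.

The rank of~$\varphi$ is positive at each point. This is clear outside~$R$. At a point of~$E_p$, one of the
coordinates, say~$x$, generates $(z)$. Then $x$ is a unit times a nonconstant monomial in the equations of the
components of~$R$, and the logarithmic form $dx/x$ does not vanish. Thus, in suitable local bases,
$\varphi$ is the diagonal matrix with entries $1$ and~$b$. We define $\cN$ as the kernel of $\varphi|_B$ twisted
by $\cO(-Z)$. It is a line subbundle, and it has property~\eqref{N.log}.

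Over a node, there is a single blow-up and $B=\tD$. In the chart $x=z$, $y=zb$ we have
$dy/z=b\,(dz/z+db/b)$, which proves~\eqref{N.node}.

An exceptional component~$E$ of~$B$ is mapped to a single point of the first blow-up of some proper
center~$p$. Hence, the same coordinate~$x$ generates $(z)$ at all points of~$E$, and $dx$ is complementary
to~$\cN$ along~$E$. It follows that $\cN|_E$ is trivial. On~$\tD$, the subbundle~$\cN$ is the kernel of
$\pi^*\Omega|_{\tD}\to\Omega_{\tD}$, as this is so at the general points. The cokernel of the latter map has
length $(Z-R)\cdot\tD=\rho$, because each branch of~$D$ contributes its multiplicity minus one. Therefore,
$\deg\cN|_{\tD}=K\cdot D-(\gamma-\rho)$, and \eqref{N.degree} follows.
\end{proof}

\subsection{The construction}\label{s.construction}
Let $k$ be the denominator of~$\alpha$. Choose equations of $Z$ and~$B$ on a finite open cover of~$\tX$ and
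adjoin their $k$-th roots to the field $\C(X)$. We obtain a Galois extension; let $G$ be its group.
Take for $f\colon Y\to\tX$ a $G$-equivariant projective resolution of the normalization of~$\tX$ in this
extension. Then $\alpha Z$ and $\alpha B$ are \emph{integral} effective divisors on~$Y$. We denote their
local equations by $z^\alpha$ and~$b^\alpha$.

We modify the bundle $S^2\Omega$ on~$Y$ in two steps.

\subsubsection{Step $1$}
For a proper center~$p$, the subscheme $\alpha E_p\subset Y$ lies in the scheme theoretic fiber over~$p$.
Hence, the restriction of $S^2\Omega$ to $\alpha E_p$ is the trivial bundle with fiber $S^2\Omega_p$. Define a subspace
$U_p\subset S^2\Omega_p$ of dimension~$r_p$ as follows:
\begin{itemize}
\item if $p=\{xy=0\}$ is a node, then $U_p$ is spanned by $dx^2$, $dy^2$, and $r_p=2$;
\item otherwise, $U_p=S^2\Omega_p$ and $r_p=3$.
\end{itemize}
Let $\cS$ be the modification of $S^2\Omega$ along the constant subbundles $U_p$ over the divisors $\alpha E_p$.
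Then $\cS\subset S^2\Omega(\alpha Z)$, with equality outside the fibers over the nodes. Near such a fiber, $\cS$ has the
basis $z^{-\alpha}dx^2$, $z^{-\alpha}dy^2$, $dx\,dy$.

\subsubsection{Step $2$}
Since $\alpha B$ is a subscheme of $f^*B$, the pull-back of~$\cN$ gives us a line subbundle
$\cM:=\cN^2(\alpha Z)$ of $S^2\Omega(\alpha Z)|_{\alpha B}$. Outside the fibers over the nodes, this is a subbundle
of $\cS|_{\alpha B}$. By Lemma~\ref{lem.N}\eqref{N.node}, near such a fiber $\cM$ is generated by
$z^{-\alpha}dy^2$ (or by $z^{-\alpha}dx^2$, for the other branch), and this element is part of a basis of~$\cS$.
Hence, $\cM$ extends to a subbundle of $\cS|_{\alpha B}$, which is still isomorphic to $\cN^2(\alpha Z)$.

Let $\cT$ be the modification of~$\cS$ along~$\cM$. Near a point of~$\alpha B$, we have
\begin{equation}\label{eq.T}
\cT=\cS+\cO_Y\cdot(zb)^{-\alpha}\omega^2,
\end{equation}
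where $\omega$ is a local section of $\pi^*\Omega$ generating~$\cN$, chosen as in Lemma~\ref{lem.N}\eqref{N.node}
over the nodes.

\subsubsection{The Higgs field}
Consider the $G$-equivariant bundle of rank six
\[
\cV=\cV(D,\alpha):=\cO_Y\oplus\Omega\oplus\cT.
\]
Write $\eta\mapsto\bar\eta$ for the natural map $\Omega\to\Omega_Y$ and define~$\theta$ at the generic point of~$Y$ by
\[
\theta(1)=0,\qquad\theta(\eta)=1\otimes\bar\eta,\qquad
\theta(\eta_1\eta_2)=\eta_1\otimes\bar\eta_2+\eta_2\otimes\bar\eta_1.
\]
In other words, $\theta$ takes a polynomial of degree at most two on the tangent plane to its differential.
Partial derivatives commute, so that $\theta\wedge\theta=0$.

\begin{lemma}\label{lem.Higgs}
The field $\theta$ is regular, that is, $(\cV,\theta)$ is a Higgs bundle on~$Y$.
\end{lemma}

\begin{proof}
In view of~\eqref{eq.T} and the inclusion $\cS\subset S^2\Omega(\alpha Z)$, it suffices to show that the forms
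$z^{-\alpha}\bar\eta$, $\eta\in\Omega$, and $(zb)^{-\alpha}\bar\omega$ are regular. By Lemma~\ref{lem.N},
\[
z^{-\alpha}\bar\eta\in z^{1-\alpha}f^*\Omega_{\tX}(\log R),\qquad
(zb)^{-\alpha}\bar\omega\in(zb)^{1-\alpha}f^*\Omega_{\tX}(\log(\tD+R)).
\]
The pull-back of a logarithmic form has at most simple poles, which lie over the polar divisor. These poles are
cancelled, since the regular functions $z^{1-\alpha}$ and $(zb)^{1-\alpha}$ vanish on $f^{-1}(R)$ and
$f^{-1}(\tD\cup R)$, respectively.
\end{proof}

\subsection{The discriminant}\label{s.discriminant}
The point of the construction is that the following estimate does not depend on the types of the singularities of~$D$.

\begin{proposition}\label{prop.discr}
One has
\[
\frac{\Delta(\cV)}{\deg f}\le40d(d-1)^2+8\alpha K\cdot D-24\alpha\nu
+\alpha^2\min\bigl\{6\nu+D^2,\ 5\nu+6s\bigr\}.
\]
\end{proposition}

\begin{proof}
All intersection numbers on~$Y$ are divided by $\deg f$; by the projection formula, they can then be computed
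on~$\tX$. For the unmodified bundle $\cV_0:=\cO\oplus\Omega\oplus S^2\Omega$, we have $c_1(\cV_0)=4K$ and
$\ch_2(\cV_0)=3K^2-5c_2(X)$. Thus, by~\eqref{eq.Chern},
\[
\Delta(\cV_0)=20\bigl(3c_2(X)-K^2\bigr)=40d(d-1)^2.
\]
Applying~\eqref{eq.modification} to both steps and using Lemma~\ref{lem.N}\eqref{N.degree}, we obtain
\begin{align*}
c_1(\cV)&=4K+\alpha B+\alpha\sum_pr_pE_p,\\
\ch_2(\cV)&=\ch_2(\cV_0)-\frac{\alpha^2}2\sum_pr_p+2\alpha(\nu+\rho)+\alpha^2Z\cdot B+\frac{\alpha^2}2B^2.
\end{align*}
Here,
\[
B=\pi^*D-\sum_pm_pE_p-\sum\nolimits'(m_q-1)E_q-\sum\nolimits''m_qE_q,
\]
and the adjunction formula for~$\tD$ reads
\begin{equation}\label{eq.adjunction}
D^2=-\nu+\sum m_q(m_q-1),
\end{equation}
the last sum running over all centers. Hence,
\[
Z\cdot B=\sum_pm_p,\qquad B^2=-\nu-\sum_pm_p+\sum\nolimits'(m_q-1)-\rho,
\]
and we arrive at
\begin{align*}
c_1^2(\cV)&=16K^2+8\alpha K\cdot D
+\alpha^2\Bigl(D^2-\sum_p(m_p-r_p)^2-\sum\nolimits'(m_q-1)^2-\sum\nolimits''m_q^2\Bigr),\\
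\ch_2(\cV)&=\ch_2(\cV_0)+2\alpha(\nu+\rho)
+\frac{\alpha^2}2\Bigl(-\nu-\rho+\sum_p(m_p-r_p)+\sum\nolimits'(m_q-1)\Bigr).
\end{align*}
In $\Delta=c_1^2-12\ch_2$, the number $\rho$ appears with the coefficient $6\alpha^2-24\alpha\le-18\alpha^2$. Therefore,
\begin{equation}\label{eq.discr}
\Delta(\cV)\le40d(d-1)^2+8\alpha K\cdot D-24\alpha\nu+\alpha^2\Bigl(6\nu+D^2-\sum_p\kappa_p\Bigr),
\end{equation}
where, with the sums restricted to the centers lying over~$p$,
\[
\kappa_p:=(m_p-r_p)(m_p-r_p+6)+\sum\nolimits'(m_q-1)(m_q+5)+\sum\nolimits''m_q(m_q+18).
\]
Let $\lambda_p:=\sum m_q(m_q-1)-\kappa_p$, the sum running over~$p$ itself and all centers over~$p$.
By~\eqref{eq.adjunction}, the last parenthesis in~\eqref{eq.discr} equals $5\nu+\sum_p\lambda_p$. Thus, it remains to
check that $\kappa_p\ge0$ and $\lambda_p\le6$.

If $p$ is a node, then $\kappa_p=0$ and $\lambda_p=2$. In all other cases, the first term of~$\kappa_p$ is $m_p^2-9$, and
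\[
\lambda_p=9-m_p-5\sum\nolimits'(m_q-1)-19\sum\nolimits''m_q.
\]
Both inequalities are immediate if $m_p\ge3$. If $p$ is a double point of type $\mathbf A_i$, $i\ge3$, there is a free
center of multiplicity~$2$ over~$p$; hence, $\kappa_p\ge-5+7$ and $\lambda_p\le7-5$. Finally, if $p$ is an ordinary cusp,
there is a satellite center over~$p$; hence, $\kappa_p\ge-5+19$ and $\lambda_p\le7-19$.
\end{proof}

Combining Proposition~\ref{prop.discr} and Corollary~\ref{cor.BG} and substituting $\nu=K\cdot D-\gamma$, we obtain the two
inequalities used in the rest of the paper.

\begin{corollary}\label{cor.inequality}
If $\cV(D,\alpha)$ is $h$-semistable, then
\begin{align}
40d(d-1)^2-(16-6\alpha)\alpha K\cdot D+(24-6\alpha)\alpha\gamma+\alpha^2D^2&\ge0,\label{eq.first}\\
40d(d-1)^2-(16-5\alpha)\alpha K\cdot D+(24-5\alpha)\alpha\gamma+6\alpha^2s&\ge0.\label{eq.second}
\end{align}
\end{corollary}

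\section{Semistability}\label{S.stability}

We keep the notation of \S\ref{S.bundle} and use, instead of~$\alpha$, the parameter
\[
a:=\alpha n/d=\delta(\cT)-\delta(S^2\Omega).
\]
Then $\alpha K\cdot D=d(d-4)a$, and the slope of~$\cV$ is
\[
\mu:=\tfrac16\delta(\cV)=\tfrac16(4d-16+a).
\]

\subsection{Higgs subsheaves}\label{s.subsheaves}
Let $\cW\subset\cV$ be a $G$-invariant Higgs subsheaf with $0<\rank\cW<6$. The filtration
$\cO\subset\cO\oplus\Omega\subset\cV$ induces a filtration of~$\cW$, whose factors are $G$-invariant subsheaves
\[
\cW_0\subset\cO,\qquad\cW_1\subset\Omega,\qquad\cW_2\subset\cT.
\]
One has $\theta(\cW_i)\subset\cW_{i-1}\otimes\Omega_Y$ and $\delta(\cW)=\sum_i\delta(\cW_i)$. We call the triple
$(\rank\cW_0,\rank\cW_1,\rank\cW_2)$ the \emph{type} of~$\cW$.

\begin{proposition}\label{prop.types}
If $a\le4d-10$, then $\cV$ is $h$-semistable. If $a\le5d-14$, then each subsheaf~$\cW$ as above with
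$\delta(\cW)>\mu\rank\cW$ has type $(1,1,1)$.
\end{proposition}

\begin{proof}
At the generic point, $\cW_{i-1}$ contains the partial derivatives of all elements of~$\cW_i$. Hence,
$\cW_i\ne0$ implies $\cW_{i-1}\ne0$. Besides, if $\cW_1$ is spanned by one form~$\eta$, then $\cW_2$ consists of
multiples of~$\eta^2$. This leaves the six types in the table below. The bounds on $\delta(\cW)$ follow from
Lemma~\ref{lem.polar} and the inequality $\delta(\cW_2)\le\delta(\cW_2\cap S^2\Omega)+a$.
\[
\begin{array}{ccc}
\hline
\text{Type}&\text{Bound on $\delta(\cW)$}&\text{The bound is at most $\mu\rank\cW$}\\
\hline
(1,0,0)&0&\text{always}\\
(1,1,0)&-1&\text{always}\\
(1,2,0)&d-4&\text{always}\\
(1,1,1)&a-3&\text{if $a\le4d-10$}\\
(1,2,1)&a+d-6&\text{if $a\le5d-14$}\\
(1,2,2)&a+2d-10&\text{if $a\le8d-20$}\\
\hline
\end{array}
\]
Since $4d-10\le5d-14\le8d-20$, both statements follow.
\end{proof}

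\subsection{Proof of Addendum~\ref{ad.genus}}\label{proof.genus}
Let $u:=4d-10$ and $\gamma_+:=\max\{\gamma,0\}$. The number
\[
16(d-4)u-u^2-40(d-1)^2=8d^2-256d+500
\]
is positive for $d\ge30$, and the statement is equivalent to
\[
(8d^2-256d+500)\,n\le6d(d-4)u^2+24u\gamma_+.
\]
If $n\le ud$, this follows from $8d^2-256d+500\le6(d-4)u$. Otherwise, let $\alpha:=ud/n<1$. By
Proposition~\ref{prop.types}, the bundle $\cV(D,\alpha)$ is $h$-semistable, and the required inequality
follows from~\eqref{eq.first} and $D^2\le n^2/d$.
\qed

\subsection{Foliations}\label{s.foliations}
A saturated rank one subsheaf $N\subset\Omega$ on~$X$ is a line bundle, the conormal bundle of a foliation. It is a
subbundle outside the finite set of singular points of the foliation. An irreducible curve $C\subset X$ is
\emph{invariant} if $N$ is conormal to~$C$ at its general point.

\begin{lemma}\label{lem.foliation}
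Let $\cW$ be of type $(1,1,1)$. Then there are a number $t\ge1$ and a union $D'$ of components of~$D$ such that
\[
\delta(\cW)\le a\,\frac{n(D')}{n(D)}-3t,\qquad
s(D')\le d\bigl(d^2-4d+6+(d-4)t+t^2\bigr).
\]
\end{lemma}

\begin{proof}
The generic fiber of~$\cW_1$ is a $G$-invariant line in $\Omega\otimes\C(Y)$. By Galois descent, it comes from a
saturated subsheaf $N\subset\Omega$ on~$X$, and the generic fiber of~$\cW_2$ is that of~$N^2$. Put $t:=-\delta(N)$;
by Lemma~\ref{lem.polar}, we have $t\ge1$. Let $D'$ be the union of the invariant components of~$D$.

Curves in~$Y$ contracted to points of~$X$ do not affect~$\delta$. At the generic point of any other curve $F\subset Y$,
the sheaf~$N$ is a subbundle of~$\Omega$; let $\eta$ be its generator. At this point, $\cW_1\subset N$. If $F$ does not
lie over~$D$, then $\cT=S^2\Omega$ and $\cW_2\subset N^2$. If $F$ lies over a component~$C$ of~$D$, complete~$\omega$ to
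a basis $\omega,\omega'$ of~$\Omega$, so that $\cT$ has the basis $b^{-\alpha}\omega^2$, $\omega\omega'$, $\omega'^2$.
Then $\cW_2\subset b^{-\alpha}N^2$. If, in addition, $C$ is not invariant, the coefficient of~$\omega'^2$ in~$\eta^2$ is a unit,
and $\cW_2\subset N^2$. Altogether,
\[
\delta(\cW_0)\le0,\qquad\delta(\cW_1)\le-t,\qquad\delta(\cW_2)\le-2t+\alpha\,n(D')/d,
\]
which proves the first inequality.

Through a nonsingular point of a foliation there passes exactly one invariant branch, and this branch is smooth.
Hence, each singular point of~$D'$ is a zero of the section of $\Omega\otimes N^{-1}$ given by the inclusion. These zeros are
isolated, so that
\[
s(D')\le c_2(\Omega\otimes N^{-1})=c_2(X)-K\cdot N+N^2.
\]
Here, $-K\cdot N=d(d-4)t$, and the self-intersection of~$N$ is at most $dt^2$ by the Hodge index theorem.
\end{proof}

\begin{proposition}\label{prop.semistable}
Assume that $d\ge20$ and that $D$ is a union of rational and elliptic curves of total degree $n\ge8d^2$. Then the bundle
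$\cV(D,\alpha)$ with $\alpha=d(5d-14)/n$ is $h$-semistable.
\end{proposition}

\begin{proof}
We have $\alpha<1$, $a=5d-14$, and $\mu=(3d-10)/2$. If the bundle is not $h$-semistable, Proposition~\ref{prop.types} and
Lemma~\ref{lem.foliation} provide $t\ge1$ and a curve $D'\subset D$ of degree~$n'$ such that
\[
(5d-14)\frac{n'}n-3t>\frac{9d-30}2.
\]
Using $n'\le n$ and $t\ge1$ in turn, we conclude that
\[
t<\frac{d+2}6,\qquad\frac{n'}n>\frac{9d-24}{10d-28}>\frac9{10}.
\]
Then $(d-4)t+t^2<(d+2)(7d-22)/36<d^2/5$, and we obtain
\[
n'>\tfrac{36}5d^2,\qquad s(D')<\tfrac65d^3.
\]
Now, let $u:=4d-10$ and $\alpha':=ud/n'<5u/(36d)<1$. By Proposition~\ref{prop.types}, the bundle $\cV(D',\alpha')$ is
$h$-semistable. Since $\gamma(D')\le0$, inequality~\eqref{eq.second} for~$D'$, divided by~$d$, implies
\begin{align*}
0&\le40(d-1)^2-16(d-4)u+\frac{25(d-4)}{36d}u^2+\frac5{36}u^2\\
&=-\frac2{9d}\bigl(d(48d^2-1012d+1325)+1250\bigr).
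\end{align*}
This is a contradiction, as $48d^2-1012d+1325\ge285$ for $d\ge20$.
\end{proof}

\subsection{Proof of Theorem~\ref{th.main}}\label{proof.main}
It suffices to bound the degree~$n$ of an arbitrary finite union~$D$ of rational and elliptic curves.
Since $M(d)>10d^2$, we can assume that $n\ge8d^2$. Let $a:=5d-14$ and $\alpha:=ad/n$. By
Proposition~\ref{prop.semistable}, inequality~\eqref{eq.first} holds. Dividing it by~$d$ and using $\gamma\le0$ and
$D^2\le n^2/d$, we find
\[
\frac{6d(d-4)a^2}n\ge16(d-4)a-a^2-40(d-1)^2=3(5d^2-108d+220).
\]
The right hand side is positive for $d\ge20$; hence, $n\le M(d)$.
\qed

\subsection{Proof of Theorem~\ref{th.lines}}\label{proof.lines}
Let $D$ be the union of the lines of the first kind, so that $n$ is their number. We use Segre's valency bound:
on a smooth surface of degree $d\ge4$, a line of the first kind meets at most $8d-14$ other lines
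(see~\cite{Segre} or \cite[\S2]{RS:quintics}). Since each line has self-intersection $2-d$, we have
\[
\gamma=-2n,\qquad D^2\le(7d-12)n.
\]
Assume that $n\ge8d^2$ and take $a$ and~$\alpha$ as in \S\ref{proof.main}. Then~\eqref{eq.first} yields
\[
40d(d-1)^2-16(d-1)\alpha n+(13d-24)\alpha^2n\ge0.
\]
Substituting $\alpha n=d(5d-14)$, we obtain
\[
n\le\frac{d(13d-24)(5d-14)^2}{8(d-1)(5d-23)}
=\frac58d(13d-24)+\frac{81d(13d-24)}{8(d-1)(5d-23)}.
\]
The last term is less than~$33$ for $d\ge20$, and the first statement is proved.

For the second one, we show that, under its hypothesis, each line $l\subset X$ is of the first kind. The pencil of
residual curves restricts to a map $l\to\PP^1$ of degree $d-1>1$, which has a ramification point~$o$. Choose affine
coordinates $(x,y,w)$ centered at~$o$ so that $l=\{y=w=0\}$ and the tangent plane at~$o$ is $\{w=0\}$. Near~$o$, the surface is
the graph $w=y\psi(x,y)$, where
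\[
\psi=A_0(x)+yA_1(x)+y^2A_2(x)+\ldots,\qquad A_0(0)=A_0'(0)=0,
\]
and the residual curves are the level sets of~$\psi$. The plane section $\{y\psi=0\}$ has multiplicity at most two
at~$o$; hence, $A_1(0)\ne0$. A general point $(x,0)\in l$ is an inflection point of the level set through it if and only if
\[
A_0''A_1^2-2A_0'A_1A_1'+2A_0'^2A_2=0.
\]
If $A_0'$ vanishes at~$0$ to order $k\ge1$, the left hand side vanishes there to order exactly $k-1$. Thus, it is not
identically zero, and $l$ is of the first kind.
\qed

\end{document}
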